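# Weighted decoupling for theta functions and the mean square of $|\zeta(\frac12+it)|$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the asymptotic formula for the mean square of $|\zeta(\frac12+it)|$ on every interval of length $t^{3/10+\varepsilon}$, and show that the error term in the mean square formula is $O(T^{21/68+\varepsilon})$. The proofs iterate decoupling inequalities on a space of affine lattices.

## 1. Introduction

This paper is concerned with the quantities
$$I(t,U)=\frac1{2U}\int_{t-U}^{t+U}|\zeta(\tfrac12+i\tau)|^2d\tau,\qquad E(T)=\int_0^T|\zeta(\tfrac12+it)|^2dt-\Big(\log\frac T{2\pi}+2\gamma_0-1\Big)T,$$
where $\gamma_0$ is Euler's constant. The main results, numbered by their place in the argument, are as follows.

**Theorem 3.** *For $\varepsilon>0$, $T\ge2$ and $0<U\le T$,*
$$E(T+U)-E(T)\ll_\varepsilon T^\varepsilon\big(T^{3/10}+T^{1/4}U^{1/6}\big).$$
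*In particular, for $0<\varepsilon\le\frac12$,*
$$I\big(t,t^{3/10+\varepsilon}\big)=\log\frac t{2\pi}+2\gamma_0+O_\varepsilon(t^{-\varepsilon/2}).$$

**Theorem 4.** *For every $\varepsilon>0$ one has $E(T)=O_\varepsilon(T^{21/68+\varepsilon})$.*

Bourgain and Watt [BW], continuing work of Heath-Brown and Huxley [HH] and of Watt [W10], proved that $I(t,t^{1273/4053+\varepsilon})=O(\log t)$ and $E(T)=O(T^{1515/4816+\varepsilon})$. These are the best earlier bounds that we know of. Numerically,
$$\tfrac{1273}{4053}=0.31408\ldots,\qquad \tfrac{1515}{4816}=0.31457\ldots,\qquad \tfrac{21}{68}=0.30882\ldots.$$
In the related circle problem the exponent has since been lowered to $0.31448\ldots$ [LY], to $\frac{209}{670}$ [CGZZ], and to $\frac{293}{940}=0.31170\ldots$ [Wa]. The last of these also holds for the divisor problem.

All of those works use the Bombieri–Iwaniec method with its two spacing problems. Here we regard the whole exponential sum as one value of a function on the space of affine lattices. A large value persists on a set whose measure is easily computed, so it suffices to bound a moment of the function. We do this by applying the decoupling theorem of [BDG] repeatedly, in small neighbourhoods on which the group acts almost linearly. No second spacing problem arises.

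The sums in question have terms $(m/n)^{iT}$ with $|\log(m/n)|\asymp1/V$ (Theorem 2). For $V\ge T^{1/3}$, Poisson summation turns them into sums over lattice vectors. We then need a twelfth moment, and also a fourteenth moment that lies beyond the critical exponent for decoupling (Theorem 1). For $V<T^{1/3}$ the relevant cone is perturbed, as in [BW]. We write the sum in terms of products of theta functions and decouple with weights. These weights are controlled by sums of the very kind being estimated, and the resulting inequality improves itself.

Several of the ideas have precedents. Passing from one large value to a mean value by means of a symmetry goes back to Vinogradov. Decoupling in many small steps is used in [PS] and, for variable coefficients, in [BHS]. Our weighted inequality is a form of the refined decoupling of [GIOW]; compare [GGGHMW, Appendix A] and [CLPY]. Decoupling has entered homogeneous dynamics through projection theorems such as [GGW]. Our treatment of theta sums as functions on a homogeneous space follows [M].

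**Conventions.** We write $e(x)=e^{2\pi ix}$. Throughout, $\varepsilon>0$ is small, $T$ is large and $D=\lceil T^\varepsilon\rceil$. The notation $A\lessapprox B$ means $A\ll_\varepsilon T^{C\varepsilon}B$ with $C$ absolute. An *amplitude* is a smooth function supported in a set of bounded size about the origin, each of whose derivatives is $O(1)$. Implied constants may depend on these bounds. An error is *negligible* if it can be made $O(T^{-A})$ for any prescribed $A$. For a Schwartz function this refers to any prescribed seminorm.

## 2. Decoupling inequalities and a weighted iteration

Let $\gamma$ be a curve in $\mathbb R^d$, defined on a bounded interval, with bounded derivatives and with $|\det(\gamma',\dots,\gamma^{(d)})|\gg1$. Let $\mathcal C(J)$ denote either the arc $\gamma(J)$, or the piece of cone
$$\{a(1,\gamma(s)):a\asymp1,\ s\in J\}\subset\mathbb R^{d+1}.$$
For $p\ge2$ put $\kappa=\frac12\max\{0,\,p-d(d+1)\}$.

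**Proposition 1.** *Let $B\ge1$, and let $J$ run over boundedly overlapping intervals of length $\asymp1/B$. If each $\hat f_J$ is supported within $O(B^{-d})$ of $\mathcal C(J)$, then*
$$\Big\|\sum_Jf_J\Big\|_p^p\ll_\varepsilon B^{\kappa+\varepsilon}\Big(\sum_J\|f_J\|_p^2\Big)^{p/2}.$$

For arcs and $p=d(d+1)$ this is the theorem of [BDG], in the form given in [GLYZ, Lemma 3.6]. The other $p$ follow by the usual interpolation.

The conical case follows by the argument of [PS] and [BD], which we recall. Put $\eta=B^{-1/n}$, with $n$ large. At the cost of a factor $\eta^{-O(1)}$, incurred once, confine the first frequency coordinate to an interval of length $\eta^d$. Suppose that we have decoupled to intervals of length $\sigma\ge(B\eta)^{-1}$. Rescale such an interval to unit length by a linear map preserving the first coordinate. The other $d$ frequency coordinates now lie within $O(\eta^d)$ of a nondegenerate curve. Freezing the first space variable, we may therefore decouple to length $\sigma\eta$. After $n$ steps we are done.

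Now let $\mathcal G=SL_2(\mathbb R)\ltimes\mathbb R^2$, and let $\Gamma$ have finite index in $SL_2(\mathbb Z)\ltimes\mathbb Z^2$. Give $\Gamma\backslash\mathcal G$ its invariant probability measure. Call $g\in\mathcal G$ *tame* if its entries are at most $T^C$ in size, for a constant $C$ that may depend on $\varepsilon$. We write $\int^*$ for an integral over the image of such a set of elements. In an inequality, the $C$ on the left is arbitrary and the $C$ on the right is sufficiently large.

We say that functions $f_J(y)$, defined for $|y|\le D^5$, have *spectra* $\Omega_J$ if
$$f_J=c\tilde f_J+\text{negligible},\qquad \operatorname{supp}\widehat{\tilde f_J}\subset\Omega_J,\qquad \tilde f_J(y)\ll(T+|y|)^{O(1)}\ \text{ for all }y,$$
where $|c(y)|\asymp1$ and $c$ does not depend on $J$.

Let $F_j$ and $\omega_j\ge1$, for $0\le j<N\le T$, be continuous functions on $\Gamma\backslash\mathcal G$. It is enough that the $F_j$ be defined up to a common unimodular factor. A *block of order $k$* is the set of indices in an interval $[iD^k,(i+1)D^k)$. Its *children* are the blocks of order $k-1$ inside it. Put $F_I=\sum_{j\in I}F_j$.

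Call a block $I$ *regular* if it comes with a continuous family of tame elements $h_I(y)$, $|y|\le D^5$, having the following property. For every tame $g$, the functions $y\mapsto F_J(gh_I(y))$ attached to the children $J$ have spectra as in Proposition 1, with $B=D$ and uniform constants.

Let $\omega_j^{[r]}(g)$ be the supremum of $\omega_j(gh)$ over all products $h$ of at most $r$ elements $h_I(y)^{\pm1}$ with $I\ni j$. Put $\omega_j^*=\omega_j^{[2n]}$, where $n=\lceil\log N/\log D\rceil\ll1/\varepsilon$.

**Proposition 2.** *Suppose that the orders of the irregular blocks take an absolutely bounded number of values in $[1,n]$. Then*
$$\int^*\Big|\sum_jF_j\Big|^p\Big(\sum_j\omega_j^*\Big)^{1-p/2}\lessapprox1+N^\kappa\sum_j\int^*|F_j|^p\omega_j^{1-p/2}.$$

**Proof.** For $I$ of order $k$ put $\omega_I=\sum_{j\in I}\omega_j^{[2k]}$. Suppose that $I$ is regular. Fix $g$, and for each child $J$ put $a_J=\sum_{j\in J}\omega_j^{[2k-1]}(g)$. For every $y$,
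$$\omega_J(gh_I(y))\le a_J,\qquad\omega_I(gh_I(y))\ge\sum_Ja_J.\tag{2.1}$$

Apply Proposition 1 to the functions $\tilde f_J(y)\beta(y/D^d)$, where $\beta$ is Schwartz, $|\beta|\ge1$ on the unit ball, and $\hat\beta$ has compact support. The region $|y|>D^{d+\varepsilon}$ contributes negligibly. (We shall always have $d\le4$.) Hölder's inequality gives
$$\Big(\sum_Jx_J^2\Big)^{p/2}\le\Big(\sum_Ja_J\Big)^{p/2-1}\sum_Jx_J^pa_J^{1-p/2}.$$
Together with (2.1), this yields, up to a negligible error,
$$\int_{|y|\le D^d}\big(|F_I|^p\omega_I^{1-p/2}\big)(gh_I(y))\,dy\ll D^{\kappa+\varepsilon}\sum_J\int_{|y|\le D^{d+\varepsilon}}\big(|F_J|^p\omega_J^{1-p/2}\big)(gh_I(y))\,dy.$$
Integrate over a large tame set of $g$. By invariance of the measure,
$$\int^*|F_I|^p\omega_I^{1-p/2}\ll D^{\kappa+O(\varepsilon)}\sum_J\int^*|F_J|^p\omega_J^{1-p/2}+\text{negligible}.$$
For irregular $I$ the same inequality holds trivially with the factor $D^p$. Iterating from order $n$ down to order $0$ proves the proposition. ∎

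## 3. A fourteenth moment

For $\ell\ge1$, let $\mathcal X_\ell$ be the space of pairs $(L,\chi)$, where $L\subset\mathbb R^2$ is a lattice of covolume $1/\ell$ and $\chi$ is a character of $L$. This is a copy of $(SL_2(\mathbb Z)\ltimes\mathbb Z^2)\backslash\mathcal G$. For a function $\phi$ on $\mathbb R^2$ put
$$\mathcal F[\phi](L,\chi)=\sum_{\xi\in L\ \mathrm{primitive}}\chi(\xi)\phi(\xi).$$
A substitution
$$\phi(\xi)\mapsto e(\alpha\cdot\xi)\phi(h\xi)\qquad(\alpha\in\mathbb R^2,\ h\in SL_2(\mathbb R))\tag{3.1}$$
translates $\mathcal F[\phi]$ by an element of $\mathcal G$, and so preserves its $L^p$ norms.

Write $\xi=(u,v)$ and $s=v/u$. A *sector* is a region $u\asymp1$, $|s|\ll1$. Distinct primitive vectors in a sector have $|s-s'|\gg1/\ell$. So every $L$ has $O(\ell)$ of them.

For a tuple $(\xi_1,\dots,\xi_{14})$ put
$$p_k=\sum_{i\le7}u_is_i^k-\sum_{i>7}u_is_i^k.$$
For $X\ge Y\ge1$, let $N(\ell;X,Y)$ be the mean over $L$ of the number of tuples of primitive vectors, with $1\le u_i\le2$ and $0\le s_i\le1$, that satisfy
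$$p_0=p_1=0,\qquad|p_2|\le1/X,\qquad|p_3|\le1/Y.\tag{3.2}$$
Put $N(\ell,X)=N(\ell;X,X^{1/2})$. This is non-increasing in $X$, and is $O(\ell^{13})$.

**Theorem 1.** *One has $N(\ell,\ell^4)\ll_\varepsilon\ell^{7+\varepsilon}$.*

We use the standard comparison, by Fejér kernels, between counts and moments. Fix $L$, and consider the mean of
$$\Big|\sum_\xi c_\xi\chi(\xi)e(xus^2+yus^3)\Big|^{14}\tag{3.3}$$
over $\chi$ and over $(x,y)$ in an $X\times Y$ rectangle. If $|c_\xi|\le1$, this mean is $\ll$ the number of solutions of (3.2) in the support of $c$. If $c_\xi\ge0$ and the rectangle is centred at the origin, it is $\gg$ the number of solutions with all $c_{\xi_i}\ge1$.

Hence changing $X$ and $Y$ by bounded factors changes $N$ by a bounded factor. So does enlarging the sector. Indeed, any sector is covered by $O(1)$ images of the given one under maps $(u,v)\mapsto(\mu u,\mu^{-1}v+\nu u)$, and these preserve (3.2) up to constants.

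**Lemma 3.1.** *Let $w$ be an amplitude supported in a sector. If $|x|\asymp X\ge1$ and $|y|\le X^{1/2}$, then*
$$\big\|\mathcal F[w\,e(xus^2+yus^3)]\big\|_{L^{14}(\mathcal X_\ell)}^{14}\ll N(\ell,X).$$

**Proof.** Substitute
$$(u,v)\mapsto(\mu^{-1}(u+\tau v),\mu v),\tag{3.4}$$
and average over $1\le\mu\le2$ and $|\tau|\le cX^{-1/2}$, with $c$ small. The phase becomes
$$\frac{x\mu^3us^2}{1+\tau s}+\frac{y\mu^5us^3}{(1+\tau s)^2}=x'us^2+y'us^3+r,\qquad x'=x\mu^3,\quad y'=y\mu^5-x\mu^3\tau.$$
Both $r$ and the transformed $w$ have bounded derivatives in $(\mu,X^{1/2}\tau)$. A Fourier expansion in these two variables reduces us to bounded coefficients $c_\xi$ that do not depend on them. The point $(x',y')$ is distributed with density $O(X^{-3/2})$ in a rectangle of dimensions $O(X)\times O(X^{1/2})$. The upper bound for (3.3) now applies. ∎

Let $B\ge2$ be an integer. Write $N=N^\flat+N^\sharp$, where $N^\flat$ counts the tuples with $|p_4|\le B^{-4}$. The implied constants below do not depend on $B$.

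**Lemma 3.2.** *If $\ell\ge B$ and $X\ge B^8$, then*
$$N(\ell,X)\ll B^{8+\varepsilon/2}N',\qquad N^\flat(\ell,X)\ll B^{7+\varepsilon/2}N',\qquad\text{where}\quad N'=\sum_{X'}\frac{B^2X'}XN(\ell/B,X')$$
*and $X'$ runs over the numbers $2^iX/B^6\le X/B^2$ with $i\ge0$.*

**Proof.** Consider $\sum_\xi\chi(\xi)e(\sum_{k\le3}y_kus^k)$. Multiply it by a Schwartz function adapted to the box $|y_0|,|y_1|,|y_2|\le X$, $|y_3|\le X^{1/2}$, with Fourier support in the dual box. Apply Proposition 1 for the cone, with $d=3$, $p=14$, $\kappa=1$. Then use Hölder's inequality and average over $(L,\chi)$. This gives
$$N\ll B^{7+\varepsilon/2}\sum_JN_J,$$
where $J$ runs over $B$ intervals of length $1/B$ and $N_J$ counts the solutions with all $s_i\in J$.

For $N^\flat$, include also a term $y_4us^4$ with $|y_4|\le B^4$. Now $d=4$ and $\kappa=0$, so we save a factor $B$. The term $y_4us^4$ may afterwards be absorbed into the coefficients.

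The substitution $s=s_J+s'/B$ shows that $N_J\ll N(\ell/B;X/B^2,X^{1/2}/B^3)$. Bound this count by the mean of (3.3), with smooth nonnegative coefficients. The range $|x|\le X/B^6$ is bounded by the first term of $N'$. To each range $X'\le|x|\le2X'$ apply Lemma 3.1. ∎

**Lemma 3.3.** *If $Q\ge1$ and $X/(Q^2B^{12})$ is sufficiently large, then $N^\sharp(\ell,X)\ll Q^{-1}N(\ell,X/Q^2)$.*

**Proof.** Move the lattice by $(u,v)\mapsto(u+\tau v,v)$ and average over $|\tau|\le c$. Along this motion a fixed tuple satisfies
$$p_2'=-p_3,\qquad p_3'=-2p_4,\qquad p_4'=-3p_5=O(1).$$
It suffices to prove the following for each tuple. The time for which it is counted by $N^\sharp(\ell,X)$ is $O(1/Q)$ times the measure of the set of $|\tau|\le2c$ on which
$$p_2\ll Q^2/X,\qquad p_3\ll QX^{-1/2}.\tag{3.5}$$

Divide $[-c,c]$ into intervals of length about $c'B^{-4}$, with $c'$ small. Take one in which the tuple is counted at some time. On its threefold dilate, $p_2''$ has constant sign and $|p_2''|\asymp\eta$ for some $\eta\gg B^{-4}$. The conditions (3.2) therefore cut out at most two subintervals. Let $\Delta$ be one of them, of positive length.

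Since $|p_2|\le1/X$ and $|p_2'|\le X^{-1/2}$ on $\Delta$, we have
$$\eta|\Delta|^2\ll1/X,\qquad\eta|\Delta|\ll X^{-1/2},\qquad|\Delta|\sup_\Delta|p_2'|\ll1/X.$$
The $Q$-fold dilate of $\Delta$ has length $O(QB^2X^{-1/2})$, so it stays within the threefold dilate above. By Taylor's formula, (3.5) holds on it. These dilates overlap boundedly, and the lemma follows. ∎

**Proof of Theorem 1.** Fix $0<\beta<\frac12$. With $A=X/\ell^2$, we claim that for all $\ell,X\ge1$
$$N(\ell,X)\le C\ell^\varepsilon\Phi(\ell,X),\qquad\Phi(\ell,X)=\ell^{10}A^{-3/2}+\ell^8A^{-\beta}+\ell^7.\tag{3.6}$$
The theorem follows on taking $A=\ell^2$ and $\beta$ close to $\frac12$.

We choose $B$ large, then $\ell_0$, then $C$. The trivial bound gives (3.6) when $\ell\le\ell_0$ or $X\le B^8$. In the other cases we assume (3.6) for $\ell/B$ and all $X'$. Summing geometric series, we get
$$N'\ll C\ell^\varepsilon B^{-8-\varepsilon}\big(\ell^{10}A^{-3/2}+\ell^8A^{-\beta}+B\ell^7\big).\tag{3.7}$$
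To close the induction it is enough to prove that
$$N(\ell,X)\ll B^{-\varepsilon/2}C\ell^\varepsilon\Phi(\ell,X).\tag{3.8}$$

If $A^\beta\le\ell/B$, then $B\ell^7\le\ell^8A^{-\beta}$. So (3.8) follows from (3.7) and Lemma 3.2.

If $\ell/B<A^\beta\le\ell$, the same two results give (3.8) for $N^\flat$. Define $Q\le B^{1/(2\beta)}$ by $(A/Q^2)^\beta=\ell/B$. Lemma 3.3 and the previous case give
$$N^\sharp\ll B^{-\varepsilon/2}C\ell^\varepsilon\big(\ell^{10}(\ell/B)^{-3/(2\beta)}+Q^{2\beta-1}\ell^8A^{-\beta}+\ell^7\big).$$
Since $\beta<\frac12$ and $\ell>\ell_0$, the bracket is $O(\Phi)$.

If $A^\beta>\ell$, decrease $X$ until $A^\beta=\ell$. There $\Phi\le3\ell^7$, so (3.8) follows by monotonicity. ∎

## 4. Sums with the phase $\sqrt{hr}$

**Proposition 3.** *Let $H,R>0$, $K=HR$ and $K^2\ll P\le T$. Let $w$ be an amplitude supported in a fixed compact subset of $(0,\infty)^2$, and let $\alpha_1,\alpha_2\in\mathbb R$. Then*
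$$\Sigma=\sum_{h,r}w\Big(\frac hH,\frac rR\Big)e\Big(\alpha_1h+\alpha_2r+P\sqrt{hr/K}\Big)\lessapprox\min\big\{K^{7/12}P^{1/6},\ K^{5/7}P^{3/28}\big\}.$$

**Proof.** The terms with $\gcd(h,r)=d$ form a sum of the same kind over coprime pairs, with $K/d^2$ in place of $K$. Both bounds are summable over $d$. We may therefore restrict to coprime pairs and assume that $H,R\ge1$.

Write $\xi=(ae^t,ae^{-t})$. Then $\Sigma=\mathcal F[w\,e(Pa)](L_0,\chi_0)$, where $L_0=H^{-1}\mathbb Z\times R^{-1}\mathbb Z$ and $\chi_0$ is a suitable character.

*Passage to a mean value.* For $z=(z_0,\dots,z_4)\in[-c,c]^5$ put
$$h_z=\begin{pmatrix}e^{z_0}&0\\0&e^{-z_0}\end{pmatrix}\begin{pmatrix}1&z_3/P\\0&1\end{pmatrix}\begin{pmatrix}1&0\\z_4/P&1\end{pmatrix},\qquad\chi_z(h_z\xi)=\chi_0(\xi)e(z_1\xi_1+z_2\xi_2).$$
For small $c$ the points $x_z=(h_zL_0,\chi_z)$ of $\mathcal X_K$ are distinct. To see this, suppose that $h_z^{-1}h_{z'}$ preserves $L_0$. Its off-diagonal entries are $O(c/P)$, and are integer multiples of $H/R$ and $R/H$. So they vanish, and the diagonal entries are then integers close to $1$. Finally the character determines $z_1$ and $z_2$. In the coordinates $z$, the invariant measure has density $\asymp(KP^2)^{-1}$.

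Diagonal matrices preserve $a$. Hence $\Sigma=\mathcal F[w_z\,e(Pa)](x_z)$, where $w_z(\xi)$ has bounded derivatives in both $z$ and $\xi$. Expand $w_z$ in a Fourier series in $z$, and integrate over $z$. We obtain
$$|\Sigma|^p\ll KP^2\sup_w\int^*_{\mathcal X_K}\big|\mathcal F[w\,e(Pa)]\big|^p,\tag{4.1}$$
the supremum being over a bounded family of amplitudes.

*Decoupling.* Let $1\le\ell\le K$ and $N=K/\ell$. Split $w\,e(Pa)$ smoothly into $O(N)$ pieces $\phi_j$, supported on consecutive $t$-intervals of length $\asymp1/N$. Put $F_j=\mathcal F[\phi_j]$.

A block $I$ of order $k$ occupies an interval of length $O(\sigma)$ about some $t_I$, where $\sigma=D^k/N$. Use the linear coordinates $u=a\cosh(t-t_I)$ and $v=\sigma^{-1}a\sinh(t-t_I)$. With $s=v/u$ and $X=P\sigma^2\gg D^{2k}$, we have
$$Pa=Pu+Xu\varphi(s),\qquad\varphi(s)=\frac{\sqrt{1-\sigma^2s^2}-1}{\sigma^2}=-\frac{s^2}2+O(\sigma^2).\tag{4.2}$$

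Let $h_I(y)$ correspond to the following substitution of type (3.1). Remove the factor $e(Pu)$, apply (3.4) with $\mu=1+y_2/X$ and $\tau=y_3/X$, and multiply by $e(Pu+y_0u+y_1v)$. To first order in $y$, the phase changes by
$$y\cdot u\big(1,\ s,\ 2s\varphi'-\varphi,\ s\varphi-s^2\varphi'\big)=y\cdot u\big(1,\ s,\ -\tfrac32s^2+O(\sigma^2),\ \tfrac12s^3+O(\sigma^2)\big).$$

The remaining factor consists of the transformed amplitude and the higher order part of the phase. For $k\ge6$ and $|y|\le D^5$, its $y$-derivatives of order $n$ are $O(X^{-n/2})$. With negligible error we replace it by a Taylor polynomial in $y$, whose coefficients vanish off $\operatorname{supp}\phi_j$. Multiplication by a polynomial does not enlarge a Fourier support. So $I$ is regular, for a cone with $d=3$, whenever $k\ge6$ and $\sigma\le1/D$.

Proposition 2, with $\omega_j=1$, now gives
$$\int^*\big|\mathcal F[w\,e(Pa)]\big|^p\lessapprox N^{p/2+\kappa}\big(1+\max_j\|F_j\|_p^p\big).\tag{4.3}$$
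In the coordinates $(u,v)$ belonging to $k=0$, the piece $\phi_j$ is supported in a sector and the lattices have covolume $1/(2\ell)$.

Take first $\ell=1$ and $p=12$. Then $F_j\ll1$, and (4.1) and (4.3) give $|\Sigma|^{12}\lessapprox K^7P^2$.

The second bound is trivial if $P^3>K^8$. Otherwise take $p=14$ and $\ell=\max\{1,P^{1/2}/K\}\le K^{1/3}$. For $k=0$ we then have $X\asymp\ell^4$ and $X\sigma^2\ll1$. By (4.2), $\phi_j$ is an amplitude times $e(Pu-\frac12Xus^2)$. Lemma 3.1 and Theorem 1 give $\|F_j\|_{14}^{14}\lessapprox\ell^7$. Hence
$$|\Sigma|^{14}\lessapprox KP^2(K/\ell)^8\ell^7\ll K^{10}P^{3/2}.\qquad∎$$

## 5. A moment inequality for theta functions

View $\mathcal G$ as the group of area-preserving affine maps of the (position, frequency) plane. Let $\pi$ be its projective Schrödinger–Weil representation on the Schwartz space of $\mathbb R$. The operators $\pi(g)$ are generated by translations, unitary dilations, multiplications by $e(ax^2+bx)$, and the Fourier transform. Put
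$$\Theta[\phi](g)=\sum_{n\in\mathbb Z}(\pi(g)\phi)(n).$$

We use two standard facts ([M, §4], [CM, §§2.7–2.8]). First, $\Theta[\phi]$ is a function on $\Gamma\backslash\mathcal G$, with $\Gamma=\Gamma(2)\ltimes\mathbb Z^2$, up to a unimodular factor independent of $\phi$. Secondly, let $L_g$ be the inverse image of $\mathbb Z^2$ under the linear part of $g$. Then, for a fixed Schwartz norm $\|\cdot\|$,
$$|\Theta[\phi](g)|\ll\|\phi\|\max_{0\ne\xi\in L_g}|\xi|^{-1/2}.\tag{5.1}$$
In particular, a negligible $\phi$ has negligible theta function at tame points.

To follow the action of small group elements we use a form of the usual expansion for pseudodifferential operators. Let $\mathbf q(s,z)$ be either $(s,s^2,sz,z^2)$ or $(s,s^2,z,z^2)$. For $y\in\mathbb R^4$ with $|y|\le X/2$, put
$$A_yf(s)=\int\hat f(\eta)\,e\big(s\eta+y\cdot\mathbf q(s,\eta/X)\big)d\eta.$$
This is an operator $\pi(g)$ multiplied by a scalar of modulus $\asymp1$. It is a product of four factors, one for each coordinate of $y$. Its inverse is therefore a product of four operators $A_{y'}$ with $|y'|\ll|y|$.

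**Lemma 5.1.** *Let $D\le X\le T$ and $1\le Q\le X^{2/5}$. Let $b$ have bounded support and satisfy $b^{(n)}\ll Q^n$ for all $n\ge0$. Let $\psi$ be real, with bounded derivatives on a fixed neighbourhood of that support. Then for $|y|\ll Q$,*
$$A_y\big(b\,e(X\psi)\big)(s)=e\big(X\psi(s)+y\cdot\mathbf q(s,\psi'(s))\big)\Pi(s,y)+\text{negligible}.$$
*Here $\Pi$ is a polynomial in $y$ whose coefficients are supported in $\operatorname{supp}b$, and $\partial_s^n\Pi\ll Q^n$.*

**Proof.** Put $f=b\,e(X\psi)$. Let $\chi$ be an amplitude equal to $1$ near the range of $\psi'$. Integration by parts shows that $(1-\chi(\eta/X))\hat f(\eta)$ is negligible. Write
$$\chi(z)e(y\cdot\mathbf q(s,z))=\int k(s,r)e(rz)\,dr.$$
Up to a negligible error, $A_yf(s)=\int k(s,r)f(s+r/X)\,dr$. The kernel and its $s$-derivatives decay rapidly for $|r|$ beyond $Q(1+|s|)$. So only bounded $s$ and $|r|\le X^{9/20}$ matter.

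In that range $f(s+r/X)=e(X\psi(s)+r\psi'(s))a(s,r)$, where
$$\partial_r^na\ll X^{-n/2},\qquad\partial_s^m\partial_r^na(s,0)\ll Q^mX^{-n/2}.$$
Taylor expansion in $r$, to a large order $n_0$, gives the assertion with
$$\Pi(s,y)=\sum_{n<n_0}\frac{\partial_r^na(s,0)}{n!\,(2\pi i)^n}\Big[e(-y\cdot\mathbf q)\,\partial_z^ne(y\cdot\mathbf q)\Big]_{z=\psi'(s)}.\qquad∎$$

For the rest of this section assume that
$$T^{3/10}\ll V\le T^{1/3},\qquad T/V\le M^2\ll T^{6/5},\tag{5.2}$$
and put $\Lambda=T^{1/3}$ and $\lambda=\Lambda/V$. A *bump of width $\sigma$ at $t_0$*, where $t_0=O(1)$, is a function $b(t)=w((t-t_0)/\sigma)$ with $w$ an amplitude. Put
$$\phi_b(x)=(\Lambda/M)^{1/2}\,b(\log(x/M))\,x^{iT},\qquad\theta_b=\Theta[\phi_b].$$

The instantaneous frequency of $x^{iT}$ has slope $-\mu(t)$ at $x=Me^t$, where $\mu(t)=T/(2\pi M^2e^{2t})$. With $R^2=M^2/(T\sigma)$, define
$$|(q,r)|_{t,\sigma}^2=R^{-2}q^2+R^2(r+\mu(t)q)^2,\qquad Y_{t,\sigma}(g)=1+\max_{0\ne\xi\in L_g}|\xi|_{t,\sigma}^{-2}.$$
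This quadratic form has determinant $1$. So the set where $Y_{t,\sigma}>y$ has measure $O(1/y)$.

If $b$ has width $1/\Lambda$, then $\phi_b$ arises from an amplitude by a unitary dilation by $M/\Lambda$, a translation and a quadratic modulation. Hence (5.1) gives
$$\theta_b\ll Y_{t_0,1/\Lambda}^{1/4}.\tag{5.3}$$

Now let $I$ be an interval of length $O(\sigma)$ about $t_I$, where $D/\Lambda\le\sigma\le1/D$. Put $x=Me^{t_I}(1+\sigma s)$. Then $x^{iT}$ is a quadratic modulation times $e(X\psi(s))$, where
$$X=T\sigma^3/2\pi,\qquad\psi'(s)=s^2/(1+\sigma s).$$
Let $g_I(y)\in\mathcal G$ correspond to $A_y$, with the first choice of $\mathbf q$, conjugated by that modulation. Suppose that $b$, as a function of $s$, and $y$ are as in Lemma 5.1. Then for tame $g$ the function $y\mapsto\theta_b(gg_I(y))$ has spectrum in $\gamma(\operatorname{supp}b)$, where
$$\gamma(s)=(s,s^2,s\psi',\psi'^2)=(s,s^2,s^3,s^4)+O(\sigma).\tag{5.4}$$
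The error here is $O(\sigma)$ in every derivative.

These elements hardly affect the heights. For $t\in I$, $1/\Lambda\le\sigma_0\le\sigma$ and $|y|\ll X^{2/5}$, we have
$$Y_{t,\sigma_0}(gg_I(y))\asymp Y_{t,\sigma_0}(g).\tag{5.5}$$
Indeed, in the coordinates $(s,z)$ the linear part of $g_I(y)$ is the identity plus $O(|y|/X)$. In the same coordinates the unit ball of $|\cdot|_{t,\sigma_0}$ has axes in the ratio $O(\sigma/\sigma_0)=O(X^{1/3})$.

**Proposition 4.** *Let $b$ be a bump of width $1/V$ at $t_0$. Put $G_b=|\theta_b|^2/\lambda$ and $Y=Y_{t_0,1/V}$. Then*
$$\int^*G_b^{12}(G_b+Y)^{-5}\lessapprox1.$$

**Proof.** Split $b$ into $O(\lambda)$ bumps $b_i$ of width $1/\Lambda$, at the points $t_i=t_0+i/\Lambda$. Put $Y_i=Y_{t_i,1/\Lambda}$ and $Y'=1+Y/\lambda$. We first show that
$$\sum_iY_i^\beta\lessapprox\lambda Y'^\beta\qquad(0<\beta\le\tfrac12).\tag{5.6}$$
By Hölder's inequality it suffices to treat $\beta=\frac12$.

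In suitable linear coordinates $(u,v)$,
$$|\xi|_{t_i,1/\Lambda}^2=u^2+(v+\nu_iu)^2,\qquad|\xi|_{t_0,1/V}^2=\lambda u^2+v^2/\lambda,$$
where $\nu_0=0$ and $|\nu_i-\nu_{i'}|\asymp|i-i'|$. Counting the multiples of a shortest vector, we see that
$$Y_i^{1/2}\ll1+\#\{0\ne\xi\in L_g:|\xi|_{t_i,1/\Lambda}\le1\}.$$
Group the vectors counted here according as $|u|\asymp\alpha$, with $1/\lambda\le\alpha\le1$ dyadic. Include all smaller $|u|$ in the case $\alpha=1/\lambda$. A vector in the group $\alpha$ is counted for $O(1/\alpha)$ values of $i$, and has $|\xi|_{t_0,1/V}\ll\alpha\lambda^{1/2}$. The number of nonzero lattice vectors with $|\xi|_{t_0,1/V}\le\rho$ is $O(\rho^2+\rho Y^{1/2})$. So
$$\sum_iY_i^{1/2}\ll\lambda+\sum_\alpha\big(\alpha\lambda+(\lambda Y)^{1/2}\big),$$
which gives (5.6).

Apply Proposition 2 to $F_i=\theta_{b_i}$, with $p=20$, $\omega_i=Y_i^{4/9}$ and $h_I=g_I$. A block of order $k$ has $\sigma=D^k/\Lambda$ and $X\asymp D^{3k}$. Lemma 5.1, with $Q=D^k$, shows that it is regular for $k\ge5$, with the curve (5.4). Here $d=4$ and $\kappa=0$.

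By (5.5), $\omega_i^*\ll\omega_i$. By (5.3),
$$\int^*|F_i|^{20}\omega_i^{-9}\ll\int^*Y_i\ll\log T.$$
Using (5.6) with $\beta=\frac49$, and then (5.3) and (5.6) with $\beta=\frac14$, we conclude that
$$\int^*G_b^{10}Y'^{-4}\lessapprox1,\qquad G_b^2\lessapprox\lambda^2Y'.$$

It remains to check that $G_b^2(G_b+Y)^{-5}\lessapprox Y'^{-4}$. If $Y\le\lambda$, then $Y'\le2$ and this is clear. If $Y>\lambda$, the left side is $\lessapprox\lambda^2Y'(\lambda Y')^{-5}\le Y'^{-4}$. ∎

## 6. Bounds for exponential sums with a difference

**Theorem 2.** *Let $w(t,u)$ be an amplitude supported where $|u|\asymp1$, and let $T^{3/10}\ll V\ll M\ll T^{3/5}$. Then, for every $\varepsilon>0$,*
$$S=\sum_{m,n\ge1}w\Big(\log\frac mM,\,V\log\frac mn\Big)\Big(\frac mn\Big)^{iT}\ll_\varepsilon T^\varepsilon\frac MV\min\big\{T^{1/4}V^{1/6},\ T^{9/28}V^{-1/28}\big\}.$$

**Proof.** By symmetry we may assume that $h=m-n$ is positive, so that $h\asymp H=M/V$. For $V\le T^{6/17}$ the first term in the minimum is the smaller one.

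**Case I: $V\ge T^{1/3}$.** Put $x=(m+n)/2$. Then $T\log(m/n)=Th/x+O(T/V^3)$. The error has bounded derivatives in $(h/H,x/M)$, so it can be absorbed into the amplitude.

Apply Poisson summation over $x\in\mathbb Z+h/2$. The phase $Th/(2\pi x)+rx$ can be stationary only for $r\asymp R=T/(MV)$, and its critical value is $\sqrt{2Thr/\pi}$. Put
$$K=HR=T/V^2,\qquad P=\sqrt{2TK/\pi}\asymp T/V.$$
The method of stationary phase gives
$$S=MP^{-1/2}\sum_{h,r}(-1)^{hr}w_1\Big(\frac hH,\frac rR\Big)e\big(P\sqrt{hr/K}\big)+O(1),$$
with an amplitude $w_1$ supported in a compact subset of $(0,\infty)^2$. We have $P\gg K^2$, and
$$2(-1)^{hr}=1+(-1)^h+(-1)^r-(-1)^{h+r}.$$
Proposition 3 therefore applies, and gives exactly the two stated bounds.

**Case II: $V<T^{1/3}$ and $M^2<T/V$.** For fixed $h$, the phase has third derivative of size $T/(VM^3)$. The third derivative test [T, Theorem 5.11] and partial summation give
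$$S/H\ll M^{1/2}(T/V)^{1/6}+M(V/T)^{1/6}\ll(T/V)^{5/12}\ll T^{1/4}V^{1/6},$$
since $V\gg T^{2/7}$.

**Case III: (5.2) holds.** Let $\vartheta$ be the infimum of those $\vartheta'\ge0$ for which $S\ll T^{\vartheta'}M$ holds throughout the range of the theorem, whatever the constants in its hypotheses. Trivially $\vartheta\le1$. We shall prove that, in Case III,
$$S/H\lessapprox T^{1/4+5\vartheta/12}V^{1/6}.\tag{6.1}$$
Since $T^{1/4}V^{1/6}\ll V$, this and Cases I and II imply $\vartheta\le5\vartheta/12$. Hence $\vartheta=0$, and (6.1) becomes the required bound.

*Step 1: separation of variables.* Let $d(z)\in\mathcal G$ act by $\phi(x)\mapsto e^{z/2}\phi(e^zx)$. The number $S/H$ is the sum over $\mathbb Z^2$ of the kernel
$$\frac{\Lambda}{\lambda M}\,w\Big(\log\frac xM,V\log\frac x{x'}\Big)\Big(\frac x{x'}\Big)^{iT}.$$
For $|z|\le1$, this kernel is the image, under $d(z)$ acting in both variables, of the kernel with amplitude $e^{-z}w(t-z,u)$.

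Expand the latter amplitude in a Fourier series in $z$. Cut the $(\log x,\log x')$-plane smoothly into squares of side $c/V$, with $c$ small, and expand in a double Fourier series on each square. All the coefficients decay rapidly. It follows that
$$|S|/H\ll\sup_F\int_{-1}^1|F(d(z))|\,dz,\qquad F=\sum_{|j|\ll V}F_j,\quad F_j=\lambda^{-1}\theta_{b_j}\overline{\theta_{b_j'}}.\tag{6.2}$$
Here $b_j,b_j'$ are bumps of width $1/V$ at $j/V$, with uniform constants, and $t-t'\asymp1/V$ whenever $b_j(t)b_j'(t')\ne0$.

*Step 2: passage to a mean value.* Let $g_0(y)$ correspond to $A_{Vy}$, with the second choice of $\mathbf q$ and with $s=x/M$, $X=T/2\pi$, $\psi(s)=\log s$. Apply Lemma 5.1 with $Q=D^5V$. The spectrum of $y\mapsto F(d(z)g_0(y))$ consists of points
$$V\big(\mathbf q(s,1/s)-\mathbf q(s',1/s')\big),\qquad s-s'\ll1/V,$$
so it is bounded. Convolution with a fixed Schwartz function then shows that
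$$|F(d(z))|\ll1+\int_{|y|\le D}|F(d(z)g_0(y))|\,dy.\tag{6.3}$$

The map $(z,y)\mapsto d(z)g_0(y)$ into $\mathcal G$ is injective. The coordinates $y_1,y_3$ give translations, and $y_2,y_4$ give the two shears. In these coordinates Haar measure has density
$$\asymp\frac VM\cdot\frac V{M^2}\cdot\frac{VM}T\cdot\frac{VM^2}{T^2}=\frac{V^4}{T^3}.$$

Suppose that two such elements, with $|z|\le1$ and $|y|\le D$, differ by an element of $\Gamma$. Its off-diagonal entries are $O(DV/M^2)$ and $O(DVM^2/T^2)$. Both are $o(1)$ by (5.2), so its linear part is the identity. Its translation part is $O(DVM/T+DV/M)=O(D)$. Thus the map to $\Gamma\backslash\mathcal G$ is at most $O(D^2)$ to one.

Let $\Omega$ be the image of this map. Then (6.2) and (6.3) give
$$(|S|/H)^{12}\lessapprox1+T^3V^{-4}\sup_F\int_\Omega|F|^{12}.\tag{6.4}$$

*Step 3: weighted decoupling.* A block $I$ of order $k$ has $\sigma=D^k/V$ and $X\gg D^{3k}$. Put $h_I(y)=g_I(D^ky)$. If $k\ge26$ and $\sigma\le1/D$, then Lemma 5.1 applies with $Q=D^{k+5}$. The spectrum of $y\mapsto F_j(gh_I(y))$ consists of points
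$$D^k(\gamma(s)-\gamma(s'))=a\gamma'(s)+O(D^{-k}),\qquad a=D^k(s-s')\asymp1.$$
Since $\gamma'(s)=(1,2s,3s^2+O(\sigma),4s^3+O(\sigma))$, these blocks are regular, for a cone with $d=3$.

Take $p=12$ and
$$\omega_j=G_{b_j}+G_{b_j'}+Y_{j/V,1/V}.$$
As $|F_j|\le\max\{G_{b_j},G_{b_j'}\}$, Propositions 2 and 4 give
$$\int_\Omega|F|^{12}\Big(\sum_j\omega_j^*\Big)^{-5}\lessapprox V.\tag{6.5}$$

*Step 4: the weights on $\Omega$.* We claim that
$$\sum_j\omega_j^*\lessapprox VT^\vartheta\quad\text{on }\Omega.\tag{6.6}$$
Fix a point $d(z)g_0(y)$ of $\Omega$, and put $t_j=j/V-z$.

Consider the heights first. The argument for (5.5) also applies to $g_0(y)$, because $DV^2/T=o(1)$. So it suffices to bound $\sum_jY_{t_j,1/V}$ at the lattice $\mathbb Z^2$.

Here $R^2=M^2V/T\ge1$. The numbers $\mu(t_j)$ have size $V/R^2$ and are spaced $\gg R^{-2}$ apart. Also $V/R$ is large, by (5.2). Up to sign, an integer vector $(q,r)$ of norm less than $1$ therefore has $0<q<R$ and $-r\asymp qV/R^2$. For each such vector,
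$$\sum_j|(q,r)|_{t_j,1/V}^{-2}=\sum_j\frac{R^2/q^2}{1+R^4(\mu(t_j)+r/q)^2}\ll\frac{R^2}{q^2}.$$
So the heights contribute $\ll V+\sum_{q<R}V/q\lessapprox V$.

Next consider $G_{b_j}$; the treatment of $G_{b_j'}$ is the same. Let $h$ be one of the products in the definition of $\omega_j^*$. Repeated use of Lemma 5.1 gives
$$\pi(d(z)g_0(y)h)\phi_{b_j}=\phi_{\tilde b}+\text{negligible},$$
where $\tilde b$ is supported within $O(1/V)$ of $t_j$ and $\tilde b^{(n)}\ll(D^5V)^n$. The corresponding value of $G_{b_j}$ is, up to a negligible error,
$$\frac VM\Big|\sum_m\tilde b(\log(m/M))\,m^{iT}\Big|^2.$$

Let $\chi\ge0$ be an amplitude equal to $1$ on a sufficiently long interval about $0$, and put
$$Z(t,\tau)=\sum_m\chi\big(V(\log(m/M)-t)\big)m^{i(T+\tau)}.$$
The Fourier transform of $\tilde b$ is $O(1/V)$, and is negligible beyond $D^6V$. Use Fourier inversion and the Cauchy–Schwarz inequality. For every $t$ with $|t-t_j|\le1/V$, and uniformly in $h$, we get
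$$\Big|\sum_m\tilde b(\log(m/M))\,m^{iT}\Big|^2\lessapprox1+\frac1V\int_{|\tau|\le D^6V}|Z(t,\tau)|^2d\tau.$$
Average over $t$ and sum over $j$. The contribution to (6.6) is
$$\lessapprox V+\frac VM\max_{|\tau|\le D^6V}V\!\int\chi(t)|Z(t,\tau)|^2dt.$$

Expanding the square gives
$$V\!\int\chi(t)|Z(t,\tau)|^2dt=\sum_{m,n}w_2\Big(\log\frac mM,V\log\frac mn\Big)\Big(\frac mn\Big)^{i(T+\tau)},$$
where $w_2(t,u)=\int\chi(t-r/V)\chi(r)\chi(r-u)\,dr$ is an amplitude. The terms with $m=n$ contribute $O(M)$. The other terms split dyadically into $O(\log T)$ sums of the kind in the theorem, with $T+\tau$ in place of $T$ and with parameters $V\ll V'\ll M$. Each of these is $\lessapprox MT^\vartheta$. This proves (6.6).

Finally, (6.4), (6.5) and (6.6) give
$$(|S|/H)^{12}\lessapprox T^3V^{-4}\cdot V\cdot(VT^\vartheta)^5=T^{3+5\vartheta}V^2,$$
which is (6.1). ∎

## 7. Consequences for the mean square of $|\zeta(\frac12+it)|$

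**Lemma 7.1.** *Put $W(x)=\frac1{2\pi i}\int_{(1)}x^{-s}e^{s^2}\frac{ds}s$. Then*
$$|\zeta(\tfrac12+it)|^2=\log\frac t{2\pi}+2\gamma_0+2\sum_{m\ne n}\frac{(m/n)^{it}}{\sqrt{mn}}W\Big(\frac{2\pi mn}t\Big)+r(t),\qquad\int_{T/2}^{3T}|r(t)|\,dt\lessapprox1.$$
*Moreover $x^kW^{(k)}(x)\ll_{k,A}(1+x)^{-A}$.*

**Proof.** Put
$$Z_t(s)=\zeta(\tfrac12+s+it)\zeta(\tfrac12+s-it),\qquad\Gamma_t(s)=\pi^{-s}\frac{\Gamma(\frac14+\frac{s+it}2)\Gamma(\frac14+\frac{s-it}2)}{|\Gamma(\frac14+\frac{it}2)|^2}.$$
By the functional equation, $\Gamma_tZ_t$ is even. Hence
$$|\zeta(\tfrac12+it)|^2=\frac1{\pi i}\int_{(\varepsilon)}\Gamma_t(s)Z_t(s)e^{s^2}\frac{ds}s.$$
The range $|\operatorname{Im}s|>\log T$ is negligible. In the remaining range, Stirling's formula gives $\Gamma_t(s)=(t/2\pi)^s(1+O(T^{\varepsilon-1}))$. Also $\int_{T/2}^{3T}|Z_t(s)|\,dt\lessapprox T$, by the classical mean square bound. So we may replace $\Gamma_t(s)$ by $(t/2\pi)^s$.

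Move the contour to $\operatorname{Re}s=1$, passing poles with negligible residues, and expand $Z_t$ as a double series. The terms with $m=n$ give
$$\frac1{\pi i}\int_{(1)}\zeta(1+2s)\Big(\frac t{2\pi}\Big)^se^{s^2}\frac{ds}s=\log\frac t{2\pi}+2\gamma_0+O(1/t).$$
The bounds for $W$ follow by moving its contour. ∎

**Proof of Theorems 3 and 4.** Let $0<U\le T$ and $\Delta=T^{3/10+\varepsilon}$. Convolve the indicator functions of $[T+\Delta,T+U-\Delta]$ (which may be empty) and of $[T-\Delta,T+U+\Delta]$ with a smooth probability density of scale $\Delta$ supported in $[-\Delta,\Delta]$. This produces a minorant and a majorant of the indicator function of $[T,T+U]$. Let $\Psi$ be either of them.

Integrate the formula of Lemma 7.1 against $\Psi$. The main term differs from $\int_T^{T+U}(\log\frac t{2\pi}+2\gamma_0)\,dt$ by $O(\Delta\log T)$. Since $|\zeta|^2\ge0$, it remains only to bound the contribution of the terms with $m\ne n$.

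The terms with $mn>T^{1+\varepsilon}$ are negligible. So are those with $|\log(m/n)|\gg T^{-3/10}$, by repeated integration by parts in $t$. Split the rest smoothly into $O(\log^2T)$ dyadic pieces $m\asymp M$, $|\log(m/n)|\asymp1/V$. For fixed $t$, each piece is $M^{-1}$ times a sum $S$ as in Theorem 2. Put
$$\mathcal E(V)=\min\{T^{1/4}V^{1/6},\ T^{9/28}V^{-1/28}\}.$$
The integral of the piece against $\Psi$ is then $\lessapprox(U+\Delta)\mathcal E(V)/V$.

Alternatively, integrate by parts once in $t$. The factor $1/\log(m/n)$ is $V$ times an amplitude on the support of the piece. The function $t\,\partial_tW(2\pi mn/t)$ satisfies the same bounds as $W$, and $\int(|\Psi'|+\Psi/t)\,dt\ll1$. So the integral is also $\lessapprox\mathcal E(V)$. Therefore
$$E(T+U)-E(T)\lessapprox T^{3/10}+\sup_{V\ge1}\ \min\Big\{1,\frac{U+\Delta}V\Big\}\,\mathcal E(V).\tag{7.1}$$

The supremum is at most $T^{1/4}(U+\Delta)^{1/6}$. This proves the first assertion of Theorem 3. The second follows because, for $U\le t/2$,
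$$I(t,U)=\log\frac t{2\pi}+2\gamma_0+\frac{E(t+U)-E(t-U)}{2U}+O(U^2/t^2).$$

The function $\mathcal E$ is greatest at $V=T^{6/17}$, where it equals $T^{21/68}$. So (7.1) gives $E(2T)-E(T)\lessapprox T^{21/68}$. Summing over dyadic intervals proves Theorem 4. ∎

**Remarks.**

**(i)** The conjectured bound $E(T)\ll T^{1/4+\varepsilon}$ is not reached here. Nor is the bound $I(t,t^\varepsilon)\ll t^\varepsilon$ for all $\varepsilon>0$, which is equivalent to the Lindelöf hypothesis.

**(ii)** The exponent $\frac{21}{68}$ comes from the single scale $V=T^{6/17}$. The whole range $V\le T^{1/3}$, in which the cone is perturbed, contributes only $O(T^{11/36+\varepsilon})$ to $E(T)$.

**(iii)** For large $\ell$, the diagonal solutions and the box principle give $N(\ell,X)\gg\ell^7+\ell^{13}X^{-3/2}$. So neither the exponent $7$ nor the threshold $X=\ell^4$ in Theorem 1 can be lowered, and a better count of solutions of (3.2) cannot by itself improve Theorem 4.
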